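# THE CHAPMAN–ENSKOG APPROXIMATION THROUGH SHOCKS FOR PARTIALLY DISSIPATIVE HYPERBOLIC SYSTEMS WITH A CONVEX ENTROPY

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare a general one dimensional entropy dissipative system of balance laws, satisfying the Shizuta–Kawashima condition, with its viscous Chapman–Enskog approximation. The data have small total variation $\delta$, and the solutions may contain any number of interacting shock layers and rarefactions. Let $\varepsilon$ be the relaxation time. If the equilibrium system is strictly hyperbolic and genuinely nonlinear, the primitives of the conserved variables of the two systems differ by at most $C\varepsilon\sqrt\delta$, everywhere and for all times. This is a small fraction of the error made by replacing a single shock layer, however weak, by a jump. Linearly degenerate fields add a term $C\varepsilon\delta\sqrt{\log(2+t/\varepsilon)}$. The proof rests on an exact diagonalization of the linearized flux in an algebra of operators with memory.

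## 1. Introduction

This paper deals with the Cauchy problem for a system of balance laws

$$u_t+f(u)_x=\frac1\varepsilon\begin{pmatrix}0\\ q(u)\end{pmatrix},\qquad u=(u_c,u_d)\in\mathbb R^{n_1}\times\mathbb R^{n_2},\quad x\in\mathbb R,\tag{1.1}$$

which has a strictly convex dissipative entropy and satisfies the Shizuta–Kawashima condition [17]. For small $\varepsilon$, or for large times, $u_c$ is expected to follow an equilibrium system $U_t+f_*(U)_x=0$. The Chapman–Enskog expansion [14, 7] corrects this system to

$$U_t+f_*(U)_x=\varepsilon\,(B_*(U)U_x)_x.\tag{1.2}$$

In gas dynamics, this is the step from the Euler to the Navier–Stokes equations.

The derivation of (1.2) assumes that gradients stay bounded as $\varepsilon\to0$. However, the viscous term matters most inside shock layers, where they are of order $1/\varepsilon$. It is natural to ask whether (1.2) remains valid while shocks form, cross, merge and are eroded by rarefactions, and whether the errors made in these events accumulate.

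We answer this question for data of small total variation $\delta$ which are smooth on the scale $\varepsilon$. Suppose that the equilibrium system is strictly hyperbolic and genuinely nonlinear, and that the viscosity in (1.2) has a constant kernel in the entropy variables. Then Theorem 6.5 gives

$$\sup_{t\ge0,\ x\in\mathbb R}\ \Big|\int_{-\infty}^x(u_c-U)(t,y)\,dy\Big|\le C\varepsilon\sqrt\delta.\tag{1.3}$$

If some fields are linearly degenerate, a term $C\varepsilon\delta\sqrt{\log(2+t/\varepsilon)}$ is added. More generally, the estimate holds between any two dissipative systems with the same flux $f_*$ and the same diagonal entries of $B_*$ in the eigenbasis of $f_*'$.

To interpret (1.3), recall that a shock of strength $s$ has width $\varepsilon/s$. On an interval of this length, the means of $u_c$ and $U$ differ by $O(s\sqrt\delta)$. So (1.2) gives the position and the shape of every shock layer, with a small relative error, for all times. The equilibrium system does not. In the norm of (1.3), its error is of order $\varepsilon$ at a shock of any strength, $\varepsilon\log(t/\varepsilon)$ at a rarefaction (compare [5]), and $\delta\sqrt{\varepsilon t}$ at a contact.

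The proof has three parts. First, we write the flux of the linearized system as an operator with exponentially fading memory, acting on the conserved variables, and we diagonalize it exactly. By translation invariance, the remaining coupling between the families vanishes on travelling waves.

Second, we write each component of $u_x$ as the difference of two positive densities, of rarefaction and of compression waves, which annihilate each other. The scalar equations have no maximum principle. We replace it by Harnack bounds and a Kato inequality.

Third, we deform (1.1) into a parabolic system and estimate the derivative of the solution along the deformation, by duality. The forcing consists of terms of higher order in the expansion, which are not integrable in space and time on a shock. They are integrable against the adjoint density, which is repelled by shocks.

We now recall earlier work. Global smooth solutions of (1.1) near a constant were obtained in [10, 20]. Bianchini, Hanouzet and Natalini [4] showed that the Chapman–Enskog expansion describes their large time behavior. Their data are small in $L^1\cap H^s$ at $\varepsilon=1$, which excludes shocks and rarefaction waves. Yang and Yong [19] justified (1.2) as long as the equilibrium solution is smooth. For single travelling waves, see [1, 15, 12]. We know of no such result for general interacting waves.

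Uniform bounds on the total variation were proved by Bianchini and Bressan [3] for the identity viscosity, by Bianchini [2] for the Jin–Xin model, and by Haspot and Jana [11] for a class of nonlinear viscosities. Another route to the inviscid limit is taken in [6]. These works do not cover (1.1), so we prove the bounds we need in Section 5.

Several ideas are borrowed. The two functionals of Section 5 adapt Glimm's potential [9] and the area functional of [3]. The diagonal effective viscosity goes back to Kawashima [13]. The duality argument is in the spirit of Tadmor [18] and Evans [8], and Lemma 6.2 uses a normal form in the sense of Shatah [16].

Section 2 contains the assumptions and the deformation. The flux operator is diagonalized in Section 3, and the resulting scalar equations are studied in Section 4. Section 5 gives the decomposition in waves, and Section 6 the proof of (1.3).

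Some limitations should be noted. We work in one space dimension, and we do not treat data with true discontinuities. We do not obtain an $L^1$ estimate of order $\varepsilon$. The power of $\varepsilon$ in (1.3) is optimal, but we make no such claim for the power of $\delta$ or for the logarithm.

## 2. Basic structure of the systems

### 2.1. Assumptions

We use the entropy variable $W=(W_c,W_d)$, near $0$. In order to treat (1.1) and (1.2) together, we allow a viscous term, and also $n_2=0$:

$$u(W)_t+f(W)_x=\varepsilon\begin{pmatrix}B(W_c)\partial_xW_c\\0\end{pmatrix}_x+\frac1\varepsilon\begin{pmatrix}0\\D(W)W_d\end{pmatrix}.\tag{2.1}$$

All coefficients are smooth.

**(H1)** $u=\nabla\phi^0$ and $f=\nabla\phi^1$, with $u(0)=0$ and $u'(0)$ positive definite. The matrix $D(0)$ is negative definite. There is a constant orthogonal projection $\Pi$, possibly zero, such that $B=\Pi B\Pi$ and $B(0)$ is positive definite on the range of $\Pi$.

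**(H2)** If $(f'(0)-\lambda u'(0))\binom V0=0$ and $\Pi V=0$, then $V=0$.

For $B=0$, these are the strictly entropy dissipative systems with the Shizuta–Kawashima condition of [4].

The equilibria $W_d=0$ are parametrized by $U=u_c(W_c,0)$. Set $\bar u(U)=u(W_c,0)$ and $f_*(U)=f_c(W_c,0)$.

**(H3)** The matrix $f_*'(U)$ has distinct eigenvalues $\lambda_j(U)$, with left and right eigenvectors $l_j,r_j$. Each field is either genuinely nonlinear, $\nabla\lambda_j\cdot r_j>0$, or linearly degenerate, $\nabla\lambda_j\cdot r_j\equiv0$.

The initial datum $W_0$ is smooth, its derivatives are integrable, and

$$W_0(-\infty)=0,\qquad \sum_{i=1}^{30}\varepsilon^{i-1}\|\partial_x^iW_0\|_{L^1}+\varepsilon^{-1}\|W_{0,d}\|_{L^1}\le\delta.\tag{2.2}$$

For instance, one can take $W_{0,d}=0$ and let $W_{0,c}$ be any function of small variation, vanishing at $-\infty$, mollified on the scale $\varepsilon$.

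### 2.2. The Chapman–Enskog viscosity

On $W_d=0$, let $\Gamma=f'_{dc}-u'_{dc}(u'_{cc})^{-1}f'_{cc}$. At fixed $u_c=U$ we have $f_c=f_*(U)+\Gamma^TW_d+O(|W_d|^2)$. To first order in the gradients, and with $U_t=-f_*'U_x$, the second equation of (2.1) reads

$$\varepsilon^{-1}DW_d=\partial_tu_d(W_c,0)+\partial_xf_d(W_c,0)=\Gamma\,\partial_xW_c.\tag{2.3}$$

This gives (1.2), with $B_*=(B-\Gamma^TD^{-1}\Gamma)(u'_{cc})^{-1}$. Normalize $r_j=u'_{cc}l_j^T$ and $l_jr_j=1$, and put

$$b_j(U)=l_jB_*r_j=l_j(B-\Gamma^TD^{-1}\Gamma)l_j^T.\tag{2.4}$$

By (H2), $b_j>0$. If the kernel of $B-\Gamma^TD^{-1}\Gamma$ is constant, then (1.2) itself satisfies (H1)–(H3). In all cases we can form the parabolic system

$$U_t+f_*(U)_x=\varepsilon\Big(\sum_jb_j\,r_jl_j\,U_x\Big)_x.\tag{2.5}$$

It depends only on $f_*$ and the $b_j$, and it has the form (2.1) with viscosity $B^\flat=\sum_jb_jr_jr_j^T$.

### 2.3. A deformation

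For $\alpha\in[0,1]$, keep $D$ and replace $\phi^0$, $\phi^1$, $B$ respectively by

$$\alpha\phi^0(W)+(1-\alpha)\big(\phi^0(W_c,0)+\tfrac12|W_d|^2\big),\qquad \alpha\phi^1(W)+(1-\alpha)\phi^1(W_c,0),\qquad \alpha^2B+(1-\alpha^2)B^\flat.$$

On $W_d=0$, the $cc$ blocks of $u'$ and $f'$ are unchanged, while the $dc$ blocks are multiplied by $\alpha$. So $\Gamma$ becomes $\alpha\Gamma$, and

$$f_*\ \text{and the}\ b_j\ \text{do not depend on}\ \alpha.\tag{2.6}$$

For $\alpha=0$, the variable $u_c$ solves (2.5). We keep the initial values of $(u_c,W_d)$ independent of $\alpha$. Then (2.2) persists, up to a constant factor.

By scaling we take $\varepsilon=1$ until Theorem 6.5. The index $\alpha$ is usually omitted. Constants implied by $\lesssim$ never depend on $\alpha$, on $\delta$, or on the time interval, and $\delta$ is always chosen last.

### 2.4. Local energy estimates

Write the system as $u_t+F(u,u_x)_x=g(u)$. Its linearization is

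$$\mathbf Lh=h_t+(\mathbf Fh)_x-g'(u)h,\qquad \mathbf Fh=F_uh+F_{u_x}h_x.$$

We use $\mathbf L$ for all fields $u$, not only for solutions, in the set

$$\mathcal U=\big\{u:(-\infty,T]\times\mathbb R\to\mathbb R^{n_1+n_2}\ :\ |\partial_x^iu|+|\partial_x^iu_t|<\delta^{1/2},\ i\le25\big\}.$$

Let $\pi h=h_c$, $\iota=\bar u'(0)$, $J=e^{\partial_x^2}$, and $\tilde{\mathbf L}=\mathbf L+\gamma\iota J\pi$ with $0<\gamma\le1$.

**Lemma 2.1.** *(a) As long as $|u|\le\delta^{3/4}$, the solution can be continued, and $|\partial_x^iu|+|\partial_x^iu_t|\lesssim\delta^{3/4}$ for $i\le25$.*

*(b) There is $\gamma_0=\gamma_0(\gamma)>0$ such that, for $u\in\mathcal U$, $1\le k\le20$ and $|a|\le\gamma_0$, the solutions of $\tilde{\mathbf L}h=0$ satisfy*

$$\|e^{ax}h(t)\|_{H^k}\lesssim e^{-\gamma_0(t-s)}\|e^{ax}h(s)\|_{H^k},\qquad t\ge s.$$

*Proof.* Both statements follow from Kawashima's energy method [17, 10]. In (b), put $\omega=W'(u)h$. The symmetric $H^k$ energy, corrected by a small multiple of the compensating form, dissipates

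$$\|\omega_d\|_{H^k}^2+\|\omega_x\|_{H^{k-1}}^2+\alpha^2\|\Pi\partial_x\omega_c\|_{H^k}^2+(1-\alpha^2)\|\partial_x\omega_c\|_{H^k}^2.$$

This is uniform in $\alpha$: the compensating matrix for $\alpha=1$ works for $\alpha$ near $1$, and none is needed elsewhere. The highest order commutators of each viscous term are absorbed by its own dissipation. The added term contributes $\gamma(\pi h,(u'_{cc})^{-1}J\pi h)$, so the total dissipation is at least $c\gamma\|h\|_{H^k}^2$. The variable coefficients and the weight cost $C(\delta^{1/2}+|a|)\|h\|^2_{H^k}$.

For (a), apply the same computation to $W$ in $H^{29}$, with the weight $1/\cosh a(x-x_0)$. The energy satisfies $\mathcal E'+c\mathcal E\lesssim\sup|u|^2$, uniformly in $x_0$. □

We extend the solution to $t<0$ as $u(0)+t\chi(t)u_t(0)$, where $\chi$ is a cutoff equal to $1$ near $0$. In the situation of (a), the extension belongs to $\mathcal U$.

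## 3. The flux operator

### 3.1. Operators with memory

Write $X=(t,x)$ and $Y=(s,y)$, always with $s\ge0$, and $|Y|=s+|y|$. For a small $\gamma_1\ll\gamma_0$, set

$$\langle V\rangle(X)=\sup_Ye^{-\gamma_1|Y|}|V(X-Y)|,\qquad \langle V\rangle_k=\sum_{i\le k}\langle\partial_x^iV\rangle.$$

Consider operators $(A\rho)(X)=\int A(X,Y)\rho(X-Y)\,dY$ whose kernel $A(X,\cdot)$ is a fixed function of the past history $u(X-\cdot)$, for $u\in\mathcal U$. Let $d$ denote differentiation with respect to $u$. We write $A\in\mathcal A$ if, for $i\le3$ and $l\le2$, the kernel of $\partial_x^l\,d^iA(V_1,\dots,V_i)$ is bounded by $\mathsf e_{il}(Y)\prod_m\langle V_m\rangle_{12}(X)$, where

$$\sum_{i,l}\frac{\varrho^i}{i!}\int\mathsf e_{il}(Y)\,e^{(5-i)\gamma_1|Y|}\,dY<\infty.$$

Here $\varrho>0$ is a small constant. By the Leibniz rule, the least such sum is a Banach algebra norm. We adjoin to $\mathcal A$ the translations in $x$, the translation by $y$ having norm $e^{5\gamma_1|y|}$. Translation invariance gives

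$$A_t:=[\partial_t,A]=dA(u_t),\qquad A_x:=[\partial_x,A]=dA(u_x).\tag{3.1}$$

Choose coordinates with $r_j(0)=e_j$. Unless an argument is shown, $\lambda_j$ and $b_j$ are evaluated at $0$ in this section. Define

$$\mathbf S=\tilde{\mathbf L}^{-1}\gamma\iota J,\qquad \mathcal F_0=\operatorname{diag}(\lambda_j-b_j\partial_x),\qquad \mathbf E=(\pi\mathbf F-\mathcal F_0\pi)\mathbf S,\qquad \mathcal F=\mathcal F_0+\mathbf E.$$

By Lemma 2.1(b), the kernels of $\partial_x^l\mathbf S$, $l\le19$, are $O(e^{-\gamma_0|Y|})$. Moreover $d\mathbf S=-\tilde{\mathbf L}^{-1}(d\mathbf L)\mathbf S$, so each differentiation costs two space derivatives. Hence the entries of $\mathbf S$ and $\mathbf E$ are in $\mathcal A$.

If $h$ vanishes for $t\le0$ and $\mathbf Lh=\mathbf g$, then

$$h=\mathbf S\pi h+\tilde{\mathbf L}^{-1}\mathbf g,\qquad \pi\mathbf Fh=\mathcal F\pi h+(\pi\mathbf F-\mathcal F_0\pi)\tilde{\mathbf L}^{-1}\mathbf g.\tag{3.2}$$

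Thus $\mathcal F$ gives the flux in terms of the conserved variables. For the constant field $u=\bar u(U)$, the operators $\mathbf S$ and $\mathcal F$ act on constants as $\bar u'(U)$ and $f_*'(U)$.

Let $\chi_0(t)$ be a smooth function, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. Put

$$v=\chi_0\,\pi u_x,\qquad \mathcal I(X)=e^{-\gamma_1t^+}\int e^{-\gamma_1|x-y|}\sum_{i\le25}|\partial_x^i\nabla u(0,y)|\,dy,$$

where $\nabla=(\partial_t,\partial_x)$. By (2.2), $\int\mathcal I\,dx\lesssim\delta e^{-\gamma_1t^+}$. Apply (3.2) to $\chi_0u_x$ and $\chi_0u_t$, and note that $\pi u_t=-\pi\mathbf Fu_x$. We get

$$u_x=\mathbf Sv+O(\mathcal I),\qquad u_t=-\mathbf S\mathcal Fv+O(\mathcal I),\qquad v_t+(\mathcal Fv)_x=O(\mathcal I).\tag{3.3}$$

The first $14$ space derivatives of the remainders obey the same bounds. Hence, for bounded constants $\sigma$,

$$\langle\nabla u\rangle_{14}\lesssim\langle v\rangle+\mathcal I,\qquad \langle u_t+\sigma u_x\rangle_{14}\lesssim\langle(\mathcal F-\sigma)v\rangle+\mathcal I.\tag{3.4}$$

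### 3.2. Perturbation analysis

For a constant field $u$, our operators are convolutions. We identify them with their symbols, replacing $(\partial_t,\partial_x)$ by $\zeta=(\zeta_0,\zeta_1)$ in a tube

$$\mathcal T_a=\{\Re\zeta_0\ge-a,\ |\Re\zeta_1|\le a\}.$$

A superscript $0$ on an operator means that $u=0$.

**Lemma 3.1.** *If $\gamma$, and then $\gamma_1$, are small, then $\mathbf E^0=\zeta_1\mathbf m(\zeta)$ on $\mathcal T_{5\gamma_1}$, where*

$$|\mathbf m|\le C,\qquad |\mathbf E^0|+|\mathbf m_{jj}|\le C\sqrt\gamma,\qquad \mathbf m_{jj}(0)=0,$$

*and $C$ does not depend on $\gamma$.*

*Proof.* Let $\zeta\in\mathcal T_0$, with $\zeta_1=i\xi$. Subtract from the system $\iota$ times its first block. This gives an equation for $\omega_d$, whose matrix has uniformly positive real part by (H1). Eliminating $\omega_d$, we find

$$\pi\mathbf Fh=(f_*'(0)-\zeta_1\mathcal B(\zeta))\pi h,$$

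where $\mathcal B$ is smooth, $\mathcal B=O(1+\xi^2)$ and $\mathcal B(0)=B_*(0)$. Therefore

$$\mathbf m=(\operatorname{diag}b_j-\mathcal B)\,\mathbf G,\qquad \mathbf G=\gamma e^{-\xi^2}\big(\zeta_0+\zeta_1f_*'(0)-\zeta_1^2\mathcal B+\gamma e^{-\xi^2}\big)^{-1}.$$

Outside a fixed neighborhood of $\zeta=0$, the resolvent of the system is bounded by (H2), and so $|\mathbf G|\le C\gamma e^{-\xi^2}$. Inside it, we diagonalize $f_*'(0)-\zeta_1\mathcal B$ and obtain

$$\mathbf G=\sum_k\big(e_ke_k^T+O(\xi)\big)G_k,\qquad |G_k|\le\frac{C\gamma}{\gamma+|\zeta_0+\lambda_k\zeta_1|+\xi^2}.$$

Hence $|\zeta||G_k|\le C\sqrt\gamma$. Since $b_j-\mathcal B_{jj}=O(|\zeta|)$, the claims hold on $\mathcal T_0$. They extend to a thin tube, because $\mathbf E^0$ and $\mathbf m$ are bounded and holomorphic on $\mathcal T_{\gamma_0/2}$. □

**Proposition 3.2.** *There is an invertible matrix $\Omega$, with the entries of $\Omega^{\pm1}-I$ in $\mathcal A$, such that*

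$$\Omega\mathcal F=\operatorname{diag}(\mathcal F_j)\,\Omega,\qquad \mathcal F_j=\lambda_j-b_j\partial_x+E_j,\qquad E_j\in\mathcal A.$$

*Moreover $\Omega^0(0)=I$ and $E_j^0=\zeta_1m_j(\zeta)$, with $|m_j|\le b_j/100$ on $\mathcal T_{5\gamma_1}$ and $m_j(0)=0$.*

*Proof.* By Gelfand's theorem, the spectral radius of a convolution is the supremum of its symbol on $\mathcal T_{5\gamma_1}$. So, for a suitable $C$, the commuting elements $\mathbf E^0_{jk}/(C\sqrt\gamma)$ generate a bounded semigroup $\Sigma\ni I$. Put $\|A\|'=\sup_{S\in\Sigma}\|SA\|$. Take as a new norm of $A$ the norm of left multiplication by $A$ with respect to $\|\cdot\|'$.

This algebra norm is equivalent to the old one, uniformly in $\varrho$. It does not increase the norm of translations, and $\|\mathbf E^0_{jk}\|\le C\sqrt\gamma$. Since $\|\mathbf E-\mathbf E^0\|\lesssim\varrho+\delta^{1/2}$, we can assume $\|\mathbf E\|\le C\sqrt\gamma$.

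We look for $\Omega$ with $\Omega_{jj}=I$. The required identity is equivalent to $E_j=(\Omega\mathbf E)_{jj}$ and

$$\mathcal F_{0,j}\Omega_{jk}-\Omega_{jk}\mathcal F_{0,k}=(\Omega\mathbf E)_{jk}-E_j\Omega_{jk},\qquad j\ne k.$$

If $\lambda_j>\lambda_k$, the operator on the left is inverted by

$$A\mapsto\int_0^\infty e^{-s\mathcal F_{0,j}}A\,e^{s\mathcal F_{0,k}}\,ds.$$

Otherwise we use $-\int_{-\infty}^0$. The exponentials are multiples of translations, so this inverse is bounded independently of $\gamma$. The contraction principle gives a solution with $\|\Omega-I\|\le C\sqrt\gamma$. Finally, $\Omega^0(0)=I$ because $\mathbf E^0(0)=0$, and $m_j=(\Omega^0\mathbf m)_{jj}$. □

Let $v_j=(\Omega v)_j$, $L_j=\partial_t+\partial_x\mathcal F_j$ and $\mathcal L_j=\partial_t+\mathcal F_j\partial_x$. For every constant $\sigma$,

$$L_jv_j=\big((\Omega_t+\sigma\Omega_x)v+\Omega_x(\mathcal F-\sigma)v\big)_j+O(\mathcal I).$$

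From (3.1) and (3.4), with $\sigma_*=1+\max|\lambda_j|$, we obtain the basic estimate

$$|L_jv_j|+|\partial_xL_jv_j|\lesssim\Lambda+\mathcal I\,1_{t>0},\qquad \Lambda=\langle v\rangle\inf_{|\sigma|\le\sigma_*}\langle(\mathcal F-\sigma)v\rangle.\tag{3.5}$$

### 3.3. Parabolic variables

Fix $j$ and a small $\nu>0$. Set

$$G=100\nu\,(100\nu+L_j^0)^{-1},\qquad \mathcal K=(100\nu)^{-1}E_j^0(G+G^2+G^3).$$

Then

$$\mathcal F_j-\mathcal KL_j=\lambda_j-b_j\partial_x+E_j^0G^3+(1-\mathcal K\partial_x)(E_j-E_j^0).$$

Write the sum of the last two terms as $\sqrt{\nu b_j}\,E$. The *parabolic variables* of the family $j$ are $\big(\nu t,\ \sqrt{\nu/b_j}\,(x-\lambda_jt)\big)$. In these variables,

$$\begin{aligned}L&:=\nu^{-1}(1-\mathcal K\partial_x)L_j=\partial_t-\partial_x^2+\partial_xE,\\ \mathcal L&:=\nu^{-1}(1-\mathcal K\partial_x)\mathcal L_j=\partial_t-\partial_x^2+E\partial_x.\end{aligned}\tag{3.6}$$

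On the tube $\mathcal T_4$ of the new variables, $|G|\le C(1+|\zeta_0|+|\zeta_1|^2)^{-1}$. The first part of $E$ has symbol $\zeta_1m_jG^3/b_j$, where $m_j\to0$ pointwise as $\nu\to0$. By dominated convergence and Plancherel's theorem, its kernel tends to zero in $L^1(e^{3|Y|}dY)$, together with two space derivatives. The kernels of $\mathcal K$ and $\mathcal K\partial_x$ belong to the same space.

For fixed $\nu$, the second part of $E$ is $O(\delta^{1/2})$. By (3.1), so are its first two commutators with $\partial_x$. This proves the following statement.

**Proposition 3.3.** *Let $\vartheta>0$. If $\nu$, and then $\delta$, are small, the kernels of $\partial_x^lE$ and $E\partial_x^l$, for $l\le2$, are bounded by a function $\mathsf e(Y)$ with*

$$\int\mathsf e(Y)e^{|Y|}dY\le\vartheta.\tag{3.7}$$

*For each constant vector field $\partial$, the kernel of $[\partial,\partial_x^lE]$ is bounded by*

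$$\mathsf e'(Y)\sup_{Y'}e^{-|Y'|}\langle\partial u\rangle_{12}(X-Y'),\qquad\text{where }\int\mathsf e'(Y)e^{|Y|}dY\lesssim1.$$

## 4. Scalar equations with memory

In this section we use only (3.6) and (3.7). All results also hold with time reversed and $E$ replaced by $-E^*$. This turns $L,\mathcal L$ into the adjoints $\mathcal L^*,L^*$.

Fix $\mu=10^{-3}$ and a small absolute constant $\eta\le10^{-5}$. We use a large constant $M$, and take $\vartheta$ small depending on $M$. Here $C$ is absolute, while $C_M$ may depend on $M$.

### 4.1. Oscillation and energy estimates

For functions on $\{t\le T\}$, set $H^\star(X)=\sup_Ye^{-\mu|Y|}|H(X-Y)|$ and

$$o_H(X)=\sup_Ye^{-\mu|Y|}\big(|H_x(X-Y)|+|H(X-Y)-H(X)|\big),\qquad \|H\|=\iint\sup_{|X'-X|\le1}|H(X')|\,dX.$$

Note that $o_H^\star\le2o_H$. A *weight* is a positive function with $w(X)\le C_Me^{10\eta|X-X'|}w(X')$. For a weight, $\|w(H^\star)^i\|\le C_M\|wH^i\|$ for $i=1,2$. Let $Q(X)=[t-1,t]\times[x-1,x+1]$.

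**Lemma 4.1.** *Let $o_H$ be finite, and*

$$H_t-H_{xx}+aH_x+\int k(X,Y)\big(H(X-Y)-H(X)\big)dY=g,$$

*where $|a|\le C_M$ and $\int|k|e^{|Y|/2}dY\le C_M\vartheta$. Then $o_H\le C_M\big(\|H_x\|_{L^2(Q(\cdot))}+|g|\big)^\star$.*

*Proof.* The integral is at most $C_M\vartheta\,o_H$. By interior parabolic regularity, $H_x$ and the oscillation of $H$ on the half-size box at $X$ are bounded by $C_M\big(\|H_x\|_{L^2(Q)}+\sup_Q(|g|+\vartheta o_H)\big)$. Sum along a chain of boxes from $X$ to $X-Y$, and absorb the last term. □

If $k'$ is the kernel of $E\partial_x$, then $\int k'\,dY=0$. With $H'=H(X-Y)$, the chain rule takes the form

$$\mathcal LF(H)=F'(H)\mathcal LH-F''(H)H_x^2+\int k'\big[F(H')-F(H)-F'(H)(H'-H)\big]dY.\tag{4.1}$$

**Lemma 4.2.** *Let $w$ be a weight on $\{t\ge0\}$, and $[w]=\iint|\mathcal L^*w|+\sup_t\int w\,dx$. Let $|H|+|H_x|+|\mathcal LH|\le A$ for $t\le T$. Then, on the strip $0\le t\le T$,*

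$$\|w\,o_H^2\|\le C_M\big(A^2[w]+A\|w\,\mathcal LH\|\big).$$

*Proof.* For any bounded $V$, integration by parts gives

$$\Big|\int_0^T\!\!\int w\,\mathcal LV\Big|\le C[w]\sup|V|.\tag{4.2}$$

The memory terms at $t=0$ and $t=T$ are controlled by (3.7). Take $V=H^2$ and use (4.1). This bounds $\iint wH_x^2$ by the stated quantity plus $C_M\vartheta\|wo_H^2\|$. Now apply Lemma 4.1. In that lemma, the times $t<0$ contribute at most $C_MAe^{-\mu t}$. □

### 4.2. Positive densities

For a function $\rho$ vanishing for $t\le0$, set

$$\hat\rho(X)=\sup_Ye^{-\eta|Y|}|\rho(X-Y)|,\qquad d_\rho=\hat\rho\;1_{\{\rho<\hat\rho/M\}}.$$

So $d_\rho$ measures the failure of the Harnack inequality. Given $b\ge0$, extended by zero for $t>T$, define

$$b^\square(X)=\sup_{Q(t-1,x)}b,\qquad q=\kappa*b^\square,\qquad \kappa=\frac{e^{-\eta|t|}}{\cosh\eta x},\qquad \kappa_+=\kappa\,1_{t>0}.$$

A direct computation gives

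$$b\le q,\qquad \|q\|\le C\|b\|,\qquad |Lq|+|\partial_xLq|\le C\eta q,\qquad Lq+2\eta\,\kappa_+*b^\square\ge\tfrac12\eta q.\tag{4.3}$$

**Lemma 4.3.** *Let $L\rho=s+\rho^--\varkappa\rho^+$, with $s\ge0$ and $0\le\varkappa\le\vartheta$. Then $\rho^-\le C\vartheta d_\rho$.*

*Assume also that $s\le3q$, $b\ge3d_\rho/M$ and $0<\|q\|<\infty$. Then $z=\rho+q$ and $p=Lz$ satisfy*

$$|\rho|\le z,\qquad q\le2z,\qquad \hat\rho+|z_x|\le C_Mz,\qquad z(X')\le C_Me^{2\eta|X-X'|}z(X),$$

$$-C\eta z\le p\le Cz,\qquad \iint(|p|+\varkappa\rho^+)+\sup_t\int z\,dx\le C\|q\|.$$

*Proof.* We have $(\partial_t-\partial_x^2+1)\rho^-\le\vartheta\hat\rho$, which gives the first claim. In particular $\rho^-\le d_\rho/M\le q/3$. Hence $z\ge\max(|\rho|,\,q/2,\,\hat\rho/M)$.

Next, $(\partial_t-\partial_x^2)|\rho|\le\vartheta\hat\rho+3q$. Comparison with a multiple of $e^{2\eta(t'-t)}\cosh\eta(x'-x)$ gives

$$(\hat\rho+q)(X')\le Ce^{2\eta|X-X'|}(\hat\rho+q)(X)\tag{4.4}$$

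for $t'\ge t$. For $t'\le t$, this is clear from the definitions. Since $\rho_t-\rho_{xx}=O(\hat\rho+q)$, we also have

$$|\rho_x|+[\rho]_{C^{1/3}(Q(X))}\le C(\hat\rho+q).\tag{4.5}$$

The remaining bounds follow from (4.3) and by integrating the equation. □

**Lemma 4.4.** *In the situation of Lemma 4.3, let $E'$ be either $E$ or $0$, and let $\sigma=(-z_x+E'z)/z$. Assume that $|p|+|p_x|\le C_M\bar p$ for a weight $\bar p$ with $q\le\bar p\le3z$, and that*

$$L(z\sigma)=-p_x+E'p+g_1+\partial_xg_2,\qquad |g_1|\le z.$$

*Put $\mathcal G=\|g_1\|+\|(g_2^2+g_{2,x}^2)/z\|$. Then $|\sigma|+|\sigma_x|\le C_M$, and*

$$\|z\,o_\sigma^2\|\le C_M(\|\bar p\|+\mathcal G),\qquad \|d_\rho\|\le C\|q\|+C_M(\vartheta\|\bar p\|+\mathcal G).$$

It is essential that the constant in front of $\|q\|$ does not depend on $M$.

*Proof.* Differentiating $Lz=p$ gives $|z_{xx}|\le C_Mz$. So $\sigma$ and $\sigma_x$ are bounded. With $\theta=z_x/z$, both $\sigma+\theta$ and $\sigma_x+\theta_x$ are $O(C_M\vartheta)$.

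Let $\chi$ be a cutoff vanishing on $[-1/2,1/2]$ and equal to $1$ outside $[-1,1]$. Integrate $-\int z_x\,\sigma\chi^2(\sigma/a)\,dx$ by parts and use the Cauchy–Schwarz inequality. For $a\ge\eta/4$, this gives

$$\int_{|\sigma|\ge a}z\sigma^2\,dx\le Ca^{-2}\int z\sigma_x^2\,dx.\tag{4.6}$$

Let $k$ be the kernel of $\partial_xE$, and $k^z=k(X,Y)z(X-Y)/z(X)$. Define

$$\mathcal HH:=\frac{L(zH)-pH}{z}=H_t-H_{xx}-2\theta H_x+\int k^z\big(H(X-Y)-H(X)\big)dY.\tag{4.7}$$

Then $z|\mathcal H\sigma|\le C_M\bar p+|g_1|+|g_{2,x}|$. With $\mathcal D=\iint z\sigma_x^2$, Lemma 4.1 gives $\|zo_\sigma^2\|\le C_M(\mathcal D+\|\bar p\|+\mathcal G)$.

Now integrate the identity

$$L(z\sigma^2)=2\sigma L(z\sigma)-\sigma^2p-2z\sigma_x^2+z\int k^z\big(\sigma(X-Y)-\sigma(X)\big)^2dY.$$

We integrate $\sigma p_x$ and $\sigma g_{2,x}$ by parts, and use $p^2/z\le C|p|$. Moreover $-\sigma^2p\le|p|+C\eta z\sigma^21_{|\sigma|\ge1}$, and the last term is absorbed by (4.6). We get

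$$\mathcal D\le C\|q\|+C_M(\vartheta\|\bar p\|+\mathcal G).$$

It remains to prove $\|d_\rho\|\le C(\|q\|+\mathcal D)$. Consider

$$\mathcal X=(|z_x|-\eta z/2)^++(-z_t-\eta z/2)^+.$$

Since $-z_t/z\le\sigma_x+\eta/4+|p|/z$, we have $\mathcal X\le Cz\big(\sigma_x^2+\sigma^21_{|\sigma|\ge\eta/4}\big)+|p|$. Thus $\iint\mathcal X\le C(\mathcal D+\|q\|)$.

By (4.5) and interpolation, $\hat\rho(X)\le C\int e^{-\eta|Y|}z(X-Y)\,dY$. Along the segment from $X$ to $X-Y$,

$$z(X-Y)\le e^{\eta|Y|/2}\Big(z(X)+|Y|\int_0^1\mathcal X(X-aY)\,da\Big).$$

Hence $\hat\rho\le Cz+\mathcal X'$, where $\iint\mathcal X'\le C\iint\mathcal X$.

Suppose that $d_\rho(X)\neq0$, and let $X'\in Q(X)$ with $|X'-X|\le a$. By (4.5), $z(X')\le(M^{-1}+Ca^{1/3})\hat\rho(X)+Cq(X)$. Take $a$ small and $M$ large, and use (4.4). It follows that $\hat\rho(X)\le Cq(X)+C\mathcal X'(X')$. Averaging in $X'$ completes the proof. □

### 4.3. A Kato inequality

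Let $T_YH=H(\cdot-Y)$, and consider the operator with constant coefficients

$$\mathcal H_0=\partial_t-\partial_x^2+a\partial_x+\int k(Y)(T_Y-1)\,dY,\qquad |a|\le1,\qquad \int|k|e^{|Y|/2}dY\le C_M\vartheta.$$

**Lemma 4.5.** *Let $H$ be bounded, with values in a Hilbert space, and with $H_t,H_{xx}$ uniformly locally in $L^2$. Let $\Theta(X)=H(X-\cdot)\in L^2(e^{-8\mu|Y|}dY)$, and let $\Theta_x^\perp$ be the part of $\Theta_x$ orthogonal to $\Theta$. Wherever $\Theta\ne0$,*

$$\mathcal H_0|\Theta|+\frac{|\Theta_x^\perp|^2}{2|\Theta|}\le C|\mathcal H_0\Theta|.$$

*Proof.* With $n=\Theta/|\Theta|$,

$$\mathcal H_0|\Theta|=n\cdot\mathcal H_0\Theta-\frac{|\Theta_x^\perp|^2}{|\Theta|}+\int k(Y)\big(|T_Y\Theta|-n\cdot T_Y\Theta\big)dY.\tag{4.8}$$

Fix the point $X$. The translation $T_Y$ acts on the space of histories with norm at most $e^{4\mu|Y|}$. Write $\Theta_x^\perp=\Theta_x-\beta_1\Theta$. Since $|\partial_x|\Theta|^2|\le8\mu|\Theta|^2$, we have $|\beta_1|\le4\mu$. There is $\beta_0$, with $|\beta_0|\le5\mu$, such that $\mathcal H_0e^{\beta_0t+\beta_1x}=0$. Put

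$$c(Y)=e^{-\beta_0s-\beta_1y},\qquad A=\sup_Ye^{-6\mu|Y|}|T_Y\Theta-c(Y)\Theta|\le2|\Theta|.$$

For $s=0$, integration in $y$ bounds the expression in the supremum by $C|\Theta_x^\perp|$. Hence $|\chi*\Theta-\Theta|\le C|\Theta_x^\perp|$, where $\chi$ is a mollifier in $x$ with $\int\chi e^{-\beta_1y}dy=1$. Moreover,

$$(\partial_t-\beta_0)\Theta=\mathcal H_0\Theta+(\partial_x+\beta_1-a)(\partial_x-\beta_1)\Theta-\int k\,(T_Y-c(Y))\Theta\,dY.$$

Convolve with $\chi$, which absorbs the outer derivative, and integrate in $s$. We obtain $A\le C(|\Theta_x^\perp|+|\mathcal H_0\Theta|)+C_M\vartheta A$. Therefore $A^2\le C(|\Theta_x^\perp|^2+|\Theta||\mathcal H_0\Theta|)$. Finally,

$$0\le|T_Y\Theta|-n\cdot T_Y\Theta\le\frac{|T_Y\Theta-c(Y)\Theta|^2}{2c(Y)|\Theta|}\le e^{17\mu|Y|}\frac{A^2}{|\Theta|}.$$

Insert this in (4.8). □

## 5. Decomposition in waves and global estimates

The constants are chosen in the order $M$, $\vartheta$, $\nu$, $K$, $\delta$, where $K$ is a large rate of annihilation. Until $K$ is fixed, the implied constants do not depend on it.

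### 5.1. Rarefaction and compression densities

For each family $j$, in its parabolic variables, let $\varphi=Lv_j$. Define $P^0$ and $N^0$, vanishing for $t\le0$, by

$$LP^0=\varphi^++R,\qquad LN^0=\varphi^-+R,$$

where

$$\begin{aligned}R&=2\eta\,\kappa_+*b^\square+(P^0)^-+(N^0)^--K(P^0)^+(N^0)^+,\\ b&=\delta1_{[0,1]^2}+|\varphi|+|\varphi_x|+|\mathcal KL_jv_j|+3(d_{P^0}+d_{N^0})/M.\end{aligned}$$

The function $b$ enters with a unit delay. So this system is solved step by step, as long as $u$ exists. By uniqueness, $P^0-N^0=v_j$.

We assume that, up to a time $T$,

$$|u|\le\delta^{3/4},\qquad \int(\hat P^0+\hat N^0)\,dx\le\delta^{3/4}\quad\text{for all }j,\tag{5.1}$$

and we shall improve these bounds to $O(\delta)$. By (3.5), $\int b^\square dx\lesssim\delta^{3/4}$ at every time. So Lemma 4.3 applies to $P^0$ and $N^0$. Put

$$P=P^0+q,\qquad N=N^0+q,\qquad \bar p=q+KPN.$$

Then $v_j=P-N$. We add an index to $P,N,q$ when the family must be shown. Let $z$ be one of $P,N$, and let $z'$ be the other. By Lemma 4.3, (4.3) and (4.5), the source $p=Lz$ satisfies

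$$p\ge\tfrac12\eta q-KPN,\qquad |p|+|p_x|\le C_M\bar p,\qquad \|\bar p\|\le C_M\|q\|.\tag{5.2}$$

Also $z+\int z\,dx\lesssim\delta^{3/4}$. Define

$$\theta=z_x/z,\qquad \sigma=(-z_x+Ez)/z,\qquad\text{so that}\qquad z_t+(\sigma z)_x=p.$$

In the original variables, the speed $\sigma$ is $\lambda_j(0)+O(C_M\sqrt\nu)$.

We collect all the other waves in the functions

$$\tau_j(X)=\sup_{X'}e^{-\mu|X-X'|}\Big(\mathcal I+\delta e^{-t^+}+q_j+\sum_{k\ne j}(P_k+N_k)\Big)(X'),\qquad \tau=\tau_j+z'.$$

For fixed $X$, the function $(-\partial_x+E-\sigma(X))z$ equals $z\,(\sigma-\sigma(X))$. So (3.4) and Proposition 3.3 give the following bounds for kernels at the point $X$:

$$|[\nabla,\partial_x^lE]|\lesssim\mathsf e'(Y)(z+\tau),\qquad |E_t+\sigma(X)E_x|\lesssim\mathsf e'(Y)(z\,o_\sigma+\tau).\tag{5.3}$$

It follows that Lemma 4.4 applies, with $E'=E$, $g_2=0$ and

$$g_1=E_tz+E_x(z\sigma),\qquad |g_1|\lesssim z(z\,o_\sigma+\tau).\tag{5.4}$$

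In the definition of $\Lambda$ at a point, choose the speed of the largest density at that point. This gives

$$\Lambda\lesssim\sum_zz(z\,o_\sigma+\tau),\tag{5.5}$$

where the sum is over all $2n_1$ densities. Set

$$\mathcal Q=\sum_j\|q_j\|,\qquad \mathcal W=\sum_z\|z(z\,o_\sigma+\tau)\|.$$

Both quantities are finite.

### 5.2. Interaction estimates

Let $z,\tilde z$ be positive densities with sources $p,\tilde p$, whose speeds satisfy $\sigma\ge\tilde\sigma+c$. Differentiating the potential $\iint_{x<x'}z(x)\tilde z(x')\,dx\,dx'$ gives

$$c\iint z\tilde z\le\Big(\sup_t\int z+\iint|p|\Big)\sup_t\int\tilde z+\Big(\sup_t\int z\Big)\iint|\tilde p|.\tag{5.6}$$

We apply this to $z$ and to every translate of a density of another family. For the product $zz'$ we use (5.2). The result is

$$\|z\tau\|\lesssim(\delta^{3/4}+K^{-1})\mathcal Q.\tag{5.7}$$

For interactions within one density, we need to know that $z$ is locally close to an exponential. Put

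$$e=o_\sigma+z+\tau+\bar p/z,\qquad \ell=\log z.$$

Then $e^\star\lesssim e\lesssim1$.

**Lemma 5.1.** *We have $|\nabla\ell(X-Y)-\nabla\ell(X)|\lesssim e^{\mu|Y|}e(X)$. Moreover $|\theta_x|+(|\theta|-\frac12)^+\lesssim e$.*

*Proof.* We start from

$$\ell_x=-\sigma+\int E(X,Y)e^{\ell(X-Y)-\ell(X)}dY,\qquad \ell_t=-\sigma_x-\sigma\ell_x+p/z.\tag{5.8}$$

Let $A=|\nabla(T_{Y_0}\ell-\ell)|^\star$, with $|Y_0|\le1$. Take differences in (5.8) and use (5.3). We get $A\le O(e)+C_M\vartheta A$, and summing over a chain of such translations proves the first claim.

The bound on $\theta_x$ follows by differentiating (5.8). Finally, by Lemma 4.3, the mean of $\theta$ over a long interval of fixed length is at most $1/2$ in absolute value. □

**Lemma 5.2.** $\|z^2o_\sigma\|\lesssim\delta^{3/4}(\mathcal Q+\mathcal W)$.

*Proof.* For $\varsigma>0$, consider

$$\Theta(X,X')=\big(\sigma(X-Y)-\sigma(X'-Y'),\ \varsigma\big)\in L^2\big(e^{-8\mu(|Y|+|Y'|)}dY\,dY'\big).$$

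Fix $X$ and $X'$. Let $\mathcal H_0$ be the operator (4.7) with coefficients frozen at $X$, and with $-2\theta(X)$ truncated to $[-1,1]$. By Lemma 5.1 and (5.3),

$$|(\mathcal H_0-\mathcal H)\sigma(X-Y)|\lesssim e^{3\mu|Y|}(e\,o_\sigma)(X).$$

Also $|(\mathcal H_0-\mathcal H)|\Theta||\lesssim e\,o_\sigma$ at $X$. So Lemma 4.5, applied in the variable $X$, gives

$$\mathcal H|\Theta|+\frac{|\Theta_x^\perp|^2}{2|\Theta|}\lesssim\big(|\mathcal H\sigma|^\star+e\,o_\sigma\big)(X).$$

Add the same inequality in the variable $X'$, multiply by $z(X)z(X')$, and integrate on $t=t'$. By (4.7), the terms containing $\mathcal H$ give

$$\frac d{dt}\iint z(X)z(X')|\Theta|\,dx\,dx'-2\iint p(X)z(X')|\Theta|\,dx\,dx'.$$

Since $\Theta$ is bounded, (5.4) and Lemma 4.4 yield

$$\iiint z(X)z(X')\frac{|\Theta_x^\perp|^2}{|\Theta|}\,dx\,dx'\,dt\lesssim\delta^{3/4}(\mathcal Q+\mathcal W).\tag{5.9}$$

Now let $|x-x'|\le1$. The measures defining the two histories are then comparable. Hence $|\Theta|\lesssim V+\varsigma\lesssim o_\sigma(X)+\varsigma$, where $V$ is the standard deviation of $\sigma(X'-\cdot)$.

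The vector $\Theta_x$ does not depend on $Y'$, and its second component is zero. Thus $|\Theta_x-\beta\Theta|\gtrsim|\beta|(V+\varsigma)$ for all $\beta$, and so $|\Theta_x|\lesssim|\Theta_x^\perp|$. Letting $\varsigma\to0$, we see that (5.9) bounds $\iint z^2|\Theta_x|^2/o_\sigma$.

On the other hand, Lemma 4.1 gives

$$\|z^2o_\sigma\|\lesssim\iint z^2|\Theta_x|+\delta^{3/4}(\mathcal Q+\mathcal W).$$

Here a bounded layer near $t=T$ is estimated by $\sup_t\int z^2$. The Cauchy–Schwarz inequality concludes the proof. □

### 5.3. Global estimates

By (5.7) and Lemma 5.2, $\mathcal W\lesssim(\delta^{3/4}+K^{-1})\mathcal Q$. By the definition of $b$, together with (3.5), (5.5) and Lemma 4.4,

$$\mathcal Q\le CM^{-1}\mathcal Q+O(\delta+\mathcal W),$$

where $C$ is absolute. We choose $M\ge2C$, and later $K$ large. Then $\mathcal Q\lesssim\delta$.

Lemma 4.3 and (3.4) now improve (5.1) to $O(\delta)$, because $u(t,-\infty)=0$. By continuity and Lemma 2.1(a), we can take $T=\infty$. We have proved the main result of this section.

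**Theorem 5.3.** *If $\delta$ is small, the solution is global for every $\alpha\in[0,1]$, and $\sup_t\|\nabla u(t)\|_{L^1}\lesssim\delta$. The densities are defined for all times, and each of them satisfies*

$$\sup z+\sup_t\int z\,dx+\|\bar p\|+\|z\,o_\sigma^2\|+\|z\tau\|\lesssim\delta.\tag{5.10}$$

## 6. Validity of the Chapman–Enskog expansion

### 6.1. The equation for the primitive

By the energy estimates, on bounded time intervals the solution $u^\alpha$ is continuous in $\alpha\in[0,1]$ and differentiable for $\alpha\in(0,1)$, uniformly in $x$. The function $\mathbf\Phi^\alpha=-\int_0^t\pi F^\alpha\,dt'$ is a primitive of $u_c^\alpha-u_c(0)$, and

$$\int_{-\infty}^x(u_c^1-u_c^0)\,dy=\int_0^1\partial_\alpha\mathbf\Phi^\alpha\,d\alpha.\tag{6.1}$$

For bounded times, $\partial_\alpha\mathbf\Phi^\alpha=O(\delta)$. Fix $\alpha$ and $T$, and put

$$\Phi=\chi_0\,\partial_\alpha\mathbf\Phi^\alpha,\qquad \Phi_j=(\Omega\Phi)_j,\qquad \mathcal M=\sup_{t\le T}(|\Phi|+|\Phi_x|).$$

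Use $y=(u_c,W_d)$ as coordinates, and let $h=(\partial u/\partial y)\,\partial_\alpha y$. Then $\mathbf Lh=\mathbf g$, where $-\mathbf g$ is the derivative of the equation in $\alpha$ at fixed $y$. By (2.1), $W_d$ is a linear form in $\nabla u$. Since $f_*$ does not depend on $\alpha$,

$$\mathbf g=(-\partial_xR_1,\ R_2),\qquad R_1=\partial_\alpha(\pi F^\alpha)\big|_y,$$

where $R_1,R_2$ are linear in $\nabla u$, with smooth coefficients. By (3.2), up to terms $O(\delta e^{-\gamma_1t})$,

$$\Phi_t+\mathcal F\Phi_x=-\mathcal R,\qquad \mathcal R=\chi_0R_1+(\pi\mathbf F-\mathcal F_0\pi)\tilde{\mathbf L}^{-1}\chi_0\mathbf g.$$

Up to the same terms,

$$\mathcal L_j\Phi_j=(\Omega_t\Phi)_j+\mathcal F_j(\Omega_x\Phi)_j-(\Omega\mathcal R)_j.\tag{6.2}$$

The right side is $O(\delta(1+\mathcal M))$. So parabolic regularity gives

$$\mathcal M\lesssim\delta+\max_j\sup_{t\le T}|\Phi_j|.\tag{6.3}$$

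From now on we fix a family $j$, and set

$$\bar v=P+N+\tau_j,\qquad \omega_z=o_{\log z},\qquad \mathcal O=P\omega_P+N\omega_N.$$

Then $\langle\nabla u\rangle_{14}\lesssim\bar v$ and $\omega_z\lesssim1$.

We shall *freeze the coefficients* as follows. Fix $X$ with $t\ge0$, and let $U=u_c(X)$. In the original variables, $u(X-Y)-\bar u(U)$ and its space derivatives are bounded by a multiple of $\bar v(X)(1+|Y|)e^{C\sqrt\nu|Y|}$. Hence, in an expression linear in $\nabla u$, we can evaluate all operators at the constant field $\bar u(U)$. By (3.3), we can also replace

$$u_x\ \text{ by }\ \mathbf S\Omega^{-1}e_jv_j,\qquad u_t\ \text{ by }\ -\mathbf S\Omega^{-1}e_j\mathcal F_jv_j.$$

The total error is $O(\bar v^2+\tau_j)$. What remains is a convolution of $v_j$. If its value on the constant $1$ is $c$, it equals $cv_j+O(\mathcal O)$.

On constants, the frozen $\Omega$ diagonalizes $f_*'(U)$. So $\mathcal F_j1=\lambda_j(U)$, and $\tilde r_j=\Omega^{-1}e_j$ is an eigenvector close to $e_j$.

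**Lemma 6.1.** *We have $(\Omega\mathcal R)_j=O(\mathcal O+\bar v^2+\tau_j)$. Moreover, in parabolic variables,*

$$E_x1=c\,(P-N)+O(\mathcal O+\bar v^2+\tau_j).\tag{6.4}$$

*Here $c=0$ for a linearly degenerate field, while $c(X)$ lies between two positive constants for a genuinely nonlinear field.*

*Proof.* Freeze the coefficients in $\mathcal R$, and take $v_j=1$. Then $u_x=\bar u'\tilde r_j$, $u_t=-\lambda_j(U)u_x$, and $\mathbf g=(0,R_2)$ is constant. The constant $h=\tilde{\mathbf L}^{-1}\mathbf g$ satisfies $\pi h=0$ and $-g'h=\mathbf g$. This is the derivative of (2.3) in $\alpha$, at fixed $U$ and $U_x$.

Therefore $\mathcal R=R_1+\pi\mathbf Fh$ is the derivative of the Chapman–Enskog flux, that is, $\mathcal R=-\partial_\alpha B_*\tilde r_j$. Its $j$-th component is $-\partial_\alpha b_j(U)$, which vanishes by (2.6).

Similarly, $\partial_x(E_j1)=dE_j(u_x)1$ is a convolution of $v_j$, whose value on $1$ is $\nabla\lambda_j(U)\cdot\tilde r_j$. Passing to $E$ involves a positive factor and the convolution $1-\mathcal K\partial_x$, which preserves constants. □

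The other two terms in (6.2) are removed by a normal form.

**Lemma 6.2.** *There is a function $\Psi$, vanishing for $t\le0$, such that, for $t\le T$, $|\Psi-\Phi_j|+|\Psi_x-\Phi_{j,x}|\lesssim\bar v\mathcal M$ and*

$$|\mathcal L\Psi|\lesssim\mathcal O+\bar v\,o_\Psi+(\bar v^2+\tau_j)(1+\mathcal M).\tag{6.5}$$

*Proof.* We work in the original variables, and call a term negligible if it is bounded by the last term of (6.5).

After freezing, $(\Omega_x)_{jk}\Phi_k$ is a bilinear convolution of $(v_j,\Phi_k)$. Its symbol $\mathfrak b(\zeta,\zeta')$ is bounded and holomorphic on a product of tubes, and it is $C^2$ in $U$. The terms to be removed have symbol

$$\big(\mathcal F_j(\zeta+\zeta')-\mathcal F_j(\zeta)\big)\,\mathfrak b(\zeta,\zeta').\tag{6.6}$$

Let $p_k(\zeta)=\zeta_0+\zeta_1\mathcal F_k(\zeta)$. The frozen operators satisfy $p_jv_j=O(\bar v^2+\tau_j)$ and $p_k\Phi_k=O(\bar v(1+\mathcal M))$, by (3.5) and (6.2). Hence multiples of $p_j(\zeta)$ or $p_k(\zeta')$, with exponentially localized coefficients, are negligible. We write $\approx$ for equality modulo these two symbols.

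Taylor's formula gives $\mathcal F_j(\zeta+\zeta')-\mathcal F_j(\zeta)=\zeta_0'a_0+\zeta_1'a_1$, with $a_0,a_1$ bounded. Put

$$a=a_1-a_0\mathcal F_k(\zeta'),\qquad \Delta=\zeta_1a+\mathcal F_j(\zeta+\zeta')-\mathcal F_k(\zeta').$$

Then

$$\mathcal F_j(\zeta+\zeta')-\mathcal F_j(\zeta)\approx\zeta_1'a,\qquad p_j(\zeta+\zeta')\approx\zeta_1'\Delta.$$

Both $a$ and $\Delta$ grow at most linearly in each variable, and $\Delta_0:=\Delta(0,0)=\lambda_j(U)-\lambda_k(U)$.

For a small $\nu_0>0$, let

$$\chi=\Big(\frac{\nu_0}{\nu_0+p_j(\zeta)}\Big)^{12}\Big(\frac{\nu_0}{\nu_0+p_k(\zeta')}\Big)^{12}\approx1.$$

By Proposition 3.2, $|\nu_0/(\nu_0+p_k(\zeta))|\le C\min(1,\sqrt{\nu_0}/|\zeta|)$ on a tube $\mathcal T_{\gamma_2}$, provided $\gamma_2$ and $|U|$ are small compared with $\nu_0$. Therefore $|(\Delta-\Delta_0)\chi|\le C\sqrt{\nu_0}$. The constants $\nu_0$ and $\gamma_2$ depend only on Section 3.2, and we take $\sqrt\nu\ll\gamma_2$.

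Multiplying (6.6) by $\chi$ produces a negligible error. After that, all symbols are holomorphic and integrable on the tube, so their kernels are causal and decay exponentially. We are left with $\zeta_1'a\mathfrak b\chi$.

If $k=j$, this term is $O(\bar v\,|\Phi_{j,x}|^\star)$. If $k\ne j$, set

$$\mathfrak n_k=\frac{a\,\mathfrak b\,\chi}{\Delta_0+(\Delta-\Delta_0)\chi},\qquad\text{so that}\qquad p_j(\zeta+\zeta')\,\mathfrak n_k\approx\zeta_1'a\,\mathfrak b\,\chi.$$

Define $\Psi=\Phi_j-\sum_{k\ne j}\mathfrak n_k(v_j,\Phi_k)$, with the symbols evaluated at $U=u_c(X)$. When $\mathcal L_j$ is applied, the variation of $U$ and of the coefficients contributes $O(\bar v^2\mathcal M)$. This proves (6.5) for $\mathcal L_j\Psi$. The convolution in (3.6) preserves the bound. □

### 6.2. The adjoint density

We work in parabolic variables from now on. Let $X_0=(t_0,x_0)$, with $1\le t_0\le T$. Let $\varphi_0\ge0$ be a smooth function of unit mass, supported in $\{t\le t_0,\ |X-X_0|\le r_0\}$. The radius $r_0$ is a small absolute constant, fixed before $\vartheta$. Solve backwards

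$$\mathcal L^*\psi^0=\varphi_0+(\psi^0)^-,\qquad \psi^0=0\ \text{ for }t\ge T.$$

Apply Lemma 4.3 on $\{t\ge0\}$, with time reversed and $b=\varphi_0+|\varphi_{0,x}|+3d_{\psi^0}/M$. It gives a weight $\psi=\psi^0+q^*\ge|\psi^0|$, with $[\psi]\le C\|q^*\|$.

The density $\psi$ travels with a speed close to $\lambda_j(0)$ in the original variables. So (5.6) gives $\|\psi\tau_j\|\lesssim\delta\|q^*\|$. For $z=P,N$, the function $H=\int_{-\infty}^xz$ satisfies $\mathcal LH=\int_{-\infty}^xp$. By Lemma 4.2 and (5.10), $\|\psi z^2\|\lesssim\delta^2\|q^*\|$.

Next we use Lemma 4.4, with $E'=0$, $\bar p=q^*$, $g_1=0$ and $g_2=-[\partial_x,E^*]\psi$. Here $|g_2|+|g_{2,x}|\lesssim\bar v\psi$, so $\mathcal G\lesssim\delta^2\|q^*\|$. Hence $\|d_{\psi^0}\|\le C\|q^*\|$, and $\|q^*\|\le C+CM^{-1}\|q^*\|$. We conclude that

$$[\psi]\le C,\qquad \iint(\psi^0)^-\le C\vartheta,\qquad \|\psi\tau_j\|\lesssim\delta,\qquad \|\psi\bar v^2\|\lesssim\delta^2.\tag{6.7}$$

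All integrals and norms below are taken on $0\le t\le T$. Lemma 4.2 with time reversed, applied to $\int_{-\infty}^x\psi$ and to the weight $z$, also gives

$$\|z\psi^2\|\lesssim\delta.\tag{6.8}$$

By (6.5) and Lemma 4.2,

$$\|\psi\,\mathcal L\Psi\|\lesssim\|\psi\mathcal O\|+\delta\|\psi\,o_\Psi^2\|^{1/2}+\delta(1+\mathcal M),\qquad \|\psi\,o_\Psi^2\|^{1/2}\lesssim\delta+\mathcal M+\|\psi\,\mathcal L\Psi\|.$$

We combine these with the identity

$$\iint\big(\varphi_0+(\psi^0)^-\big)\Psi=\iint\psi^0\,\mathcal L\Psi.$$

By parabolic regularity, $\iint\varphi_0\Psi$ differs from $\Psi(X_0)$ by at most $Cr_0^{1/3}(\sup|\Psi|+\sup|\mathcal L\Psi|)$, with $C$ absolute. Take the supremum over $X_0$, absorb the terms containing $r_0$ and $\vartheta$, and use (6.3). We obtain

$$\mathcal M\lesssim\delta+\max_j\ \sup_{X_0}\ \|\psi\mathcal O\|.\tag{6.9}$$

### 6.3. Estimates of the forcing term

So far we have not used genuine nonlinearity or linear degeneracy. We first write a local equation for $z=P,N$. By Lemma 5.1 and (5.8), $\omega_z\lesssim|\theta|+e$ and

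$$\frac{z(X-Y)}{z(X)}=1-\theta\,(y-s\sigma)+O\big(e^{|Y|/2}(\theta^2+e)\big).$$

Hence $Ez=az-\beta z_x+r$, where $a=E1$, $|\beta|\le1/2$ and $|r|\lesssim z(\theta^2+e)$. Integration by parts gives $\int z\theta^4\le9\int z\theta_x^2$. So, by (5.10),

$$\iint\Big(\frac{r^2}z+z\theta^4\Big)+\|ze^2\|\lesssim\delta+\iint z^3.\tag{6.10}$$

For a convex increasing function $F$ with $F(0)=0$, the equation $Lz=p$ gives

$$\frac d{dt}\int F(z)+\frac14\int F''z_x^2+\int(zF'-F)\,a_x\le\int\big(F'|p|+F''r^2\big).\tag{6.11}$$

By (6.4), with the upper sign for $P$,

$$a_x=\pm cz+O(z|\theta|+ze+\tau).\tag{6.12}$$

**Lemma 6.3.** *For a linearly degenerate field, $\|\psi\mathcal O\|\lesssim\delta\sqrt{\log(2+T)}$.*

*Proof.* Let $\varsigma=\delta/(2+T)$ and $\mathcal J=\iint z_x^2/(z+\varsigma)$. We have

$$\sup_xz\lesssim\varsigma+\Big(\delta\int\frac{z_x^2}{z+\varsigma}\,dx\Big)^{1/2},\qquad\text{and so}\qquad\iint z^3\lesssim\delta+\delta^2\mathcal J.$$

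Take $F'=\log(1+z/\varsigma)$ in (6.11). Then $F'\lesssim\log(2+T)$ and $0\le zF'-F\le z^2/(z+\varsigma)$. Since $c=0$, (6.10) and (6.12) give

$$\mathcal J\lesssim\delta\log(2+T)+\iint z^3.$$

Thus $\mathcal J+\|ze^2\|\lesssim\delta\log(2+T)$. Finally,

$$\|\psi z\omega_z\|\lesssim\varsigma T+\|z\psi^2\|^{1/2}\big(\mathcal J+\|ze^2\|\big)^{1/2},$$

and we use (6.8). □

**Lemma 6.4.** *For a genuinely nonlinear field, $\|\psi\mathcal O\|\lesssim\sqrt\delta$.*

*Proof. Step 1: spreading of the rarefactions.* We prove an integrated form of Oleinik's estimate:

$$\int_0^T\sup_xP^{3/2}\,dt\lesssim\delta.\tag{6.13}$$

Let $z=P$. By (6.12) and Young's inequality,

$$a_x\ge\tfrac12cP-O(P\theta^4+Pe^2+\tau).$$

Taking $F=P^2$ in (6.11), and using (6.10), gives $\iint P^3\lesssim\delta$. Therefore

$$m(t)=\int\big(|p|+r^2/P+P\theta^4+Pe^2+P\tau\big)dx\qquad\text{satisfies}\qquad\int_0^Tm\,dt\lesssim\delta.$$

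For $k\in2^{\mathbb Z}$, let $F_k''=k^{-1}1_{[k,2k]}$, with $F_k=0$ on $[0,k]$. Put $y_k=k^{-1/2}\int F_k(P)\,dx$. Then $F_k'\le1$ and $(PF_k'-F_k)P\gtrsim kF_k$.

If $\sup_xP\ge2k$, the Cauchy–Schwarz inequality on the set $\{3k/2<P<2k\}$ gives $\int F_k''P_x^2\gtrsim k^{3/2}/y_k$. So (6.11) yields, for some $c_1>0$,

$$\sqrt k\,y_k'+c_1k^{3/2}\big(y_k+y_k^{-1}1_{\{\sup_xP\ge2k\}}\big)\lesssim m.$$

Multiply by $2y_k/(1+y_k^2)$ and sum over $k$. The sum of the multipliers is bounded, because $y_{2k}\le y_k/\sqrt2$. We obtain

$$\frac d{dt}\sum_k\sqrt k\,\log(1+y_k^2)+c_2\sup_xP^{3/2}\lesssim m.$$

The sum is nonnegative, and it is $O(\delta)$ since $y_k\lesssim\delta/\sqrt k$. This proves (6.13).

*Step 2: a supersolution.* Let $z=P$ or $N$, and $\omega=\omega_z$. We have $\mathcal Lz=p-E_xz$ and $E_xz=z\,E_x1+O(z\bar v\omega)$. By (4.1), (5.2) and (6.4), with the upper sign for $P$,

$$\mathcal L\sqrt z\ge\sqrt z\,\Big[\frac{\theta^2}4+\frac{\eta q}{4z}\mp\frac{cz}2-C_M\vartheta\,\omega^2-O(z\omega+z^2+\tau)\Big].\tag{6.14}$$

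The function $\log z$ solves an equation of the type in Lemma 4.1, with drift $-\theta$ and right side $\mathcal Lz/z$. This right side is at most $C_Mq/z+O(\bar v)$ in absolute value. Hence

$$\|\psi\sqrt z\,\omega^2\|\le C_M\iint\psi\sqrt z\,(\theta^2+q/z)+O(\sqrt\delta).\tag{6.15}$$

Integrate (6.14) against $\psi$. By (4.2), the left side gives $O(\sqrt\delta)$. The terms containing $\omega$ are absorbed by (6.15) and Young's inequality. The terms containing $z^2$ and $\tau_j$ are bounded by (6.7). For the remaining part of $\tau$, (5.10) and (6.8) give

$$\iint\psi\sqrt z\,z'\le\|PN\|^{1/2}\|z'\psi^2\|^{1/2}\lesssim\delta.$$

For $z=N$, the term containing $c$ has the favorable sign. For $z=P$, it is bounded by (6.13). In both cases,

$$\|\psi\sqrt z\,\omega^2\|+\|\psi z^{3/2}\|\lesssim\sqrt\delta.$$

Since $2z\omega\le\sqrt z\,\omega^2+z^{3/2}$, the lemma follows. □

### 6.4. The main result

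Insert Lemmas 6.3 and 6.4 in (6.9), and use (6.1). This compares the solution of (2.1) with the solution of (2.5). Two systems with the same $f_*$ and $b_j$ lead to the same problem (2.5). Restoring $\varepsilon$, we obtain the following theorem.

**Theorem 6.5.** *Consider two systems of the form (2.1), satisfying (H1)–(H3), with the same equilibrium flux $f_*(U)$ and the same coefficients $b_j(U)$. There are $\delta_0,C>0$ with the following property.*

*Let $\varepsilon>0$ and $\delta\le\delta_0$. Let the two initial data satisfy (2.2) and have the same conserved part. Then the solutions $u$ and $\tilde u$ are smooth and global, and their total variation is at most $C\delta$.*

*If all fields are genuinely nonlinear, then for all $t\ge0$*

$$\sup_x\Big|\int_{-\infty}^x(u_c-\tilde u_c)(t,y)\,dy\Big|\le C\varepsilon\sqrt\delta.\tag{6.16}$$

*If some fields are linearly degenerate, the right side is replaced by*

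$$C\varepsilon\Big(\sqrt\delta+\delta\sqrt{\log(2+t/\varepsilon)}\Big).$$

*The second system can always be taken to be (2.5). It can be taken to be the Chapman–Enskog system (1.2) of the first one whenever $B-\Gamma^TD^{-1}\Gamma$ has a constant kernel.*

*Remark 6.6.* One integration by parts, together with the bound on the total variation, turns (6.16) into

$$\sup_{t\ge0}\|u_c(t)-\tilde u_c(t)\|_{L^2}^2\le C\varepsilon\,\delta^{3/2}.$$

*Remark 6.7.* For data of the form $W_0(x/\varepsilon)$, the supremum in $t$ of the left side of (6.16) is exactly proportional to $\varepsilon$. So the power of $\varepsilon$ cannot be improved.

The assumption on the $b_j$ cannot be dropped either. For Burgers' equation with viscosity $\varepsilon b$, the stationary shock is $-s\tanh(sx/2\varepsilon b)$. At $x=0$, its primitive differs from that of the jump by $2\varepsilon b\log2$, for every $s>0$. A wrong viscosity thus produces an error of order $\varepsilon$ which does not vanish with $\delta$.

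*Example 6.8.* **Gas dynamics.** The Navier–Stokes–Fourier equations of a polytropic gas satisfy (H1)–(H3), with $n_2=0$. Theorem 6.5 compares them with any relaxation model which satisfies (H1)–(H2) and has these equations as its Chapman–Enskog expansion. On a fixed time interval, the amounts of mass, momentum and energy in every interval agree up to $O(\varepsilon\sqrt{|\log\varepsilon|})$, whatever the wave pattern. For the Euler equations, a single contact already gives an error of order $\sqrt\varepsilon$.

*Example 6.9.* **The $p$-system with relaxation.** Consider

$$u_t+v_x=0,\qquad v_t+\sigma(u)_x=\varepsilon^{-1}(h(u)-v),$$

with $\sigma'(0)>h'(0)^2$ and $h''(0)\ne0$. This system has a convex dissipative entropy near equilibrium [7, 10]. Estimate (6.16) holds between $u$ and the solution of

$$U_t+h(U)_x=\varepsilon\big((\sigma'(U)-h'(U)^2)U_x\big)_x.$$

The data may have different limits at $\pm\infty$, and no condition on their mass is needed.

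## References

[1] N. Bedjaoui, C. Klingenberg, P. G. LeFloch, On the validity of Chapman–Enskog expansions for shock waves with small strength, arXiv:0812.3985.

[2] S. Bianchini, Hyperbolic limit of the Jin–Xin relaxation model, *Comm. Pure Appl. Math.* 59 (2006).

[3] S. Bianchini, A. Bressan, Vanishing viscosity solutions of nonlinear hyperbolic systems, *Ann. of Math.* 161 (2005).

[4] S. Bianchini, B. Hanouzet, R. Natalini, Asymptotic behavior of smooth solutions for partially dissipative hyperbolic systems with a convex entropy, *Comm. Pure Appl. Math.* 60 (2007); arXiv:0805.3614.

[5] L.-P. Chaintron, S. Daudin, Optimal rate of convergence in the vanishing viscosity for uniformly convex Hamilton–Jacobi equations, arXiv:2506.13255.

[6] G. Chen, M.-J. Kang, A. Vasseur, From Navier–Stokes to BV solutions of the barotropic Euler equations, preprint (2024).

[7] G.-Q. Chen, C. D. Levermore, T.-P. Liu, Hyperbolic conservation laws with stiff relaxation terms and entropy, *Comm. Pure Appl. Math.* 47 (1994).

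[8] L. C. Evans, Adjoint and compensated compactness methods for Hamilton–Jacobi PDE, *Arch. Ration. Mech. Anal.* 197 (2010).

[9] J. Glimm, Solutions in the large for nonlinear hyperbolic systems of equations, *Comm. Pure Appl. Math.* 18 (1965).

[10] B. Hanouzet, R. Natalini, Global existence of smooth solutions for partially dissipative hyperbolic systems with a convex entropy, *Arch. Ration. Mech. Anal.* 169 (2003).

[11] B. Haspot, A. Jana, Vanishing viscosity limit for $n\times n$ hyperbolic system of conservation laws in 1-d with nonlinear viscosity: Part-I Uniform BV estimates, arXiv:2512.15620.

[12] M.-J. Kang, N. Kim, H. Oh, Quantitative estimates for traveling wave solutions of the Navier–Stokes–Cattaneo–Christov system, arXiv:2612.34048.

[13] S. Kawashima, Large-time behaviour of solutions to hyperbolic–parabolic systems of conservation laws and applications, *Proc. Roy. Soc. Edinburgh Sect. A* 106 (1987).

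[14] T.-P. Liu, Hyperbolic conservation laws with relaxation, *Comm. Math. Phys.* 108 (1987).

[15] G. Métivier, B. Texier, K. Zumbrun, Existence of quasilinear relaxation shock profiles, arXiv:0908.4048.

[16] J. Shatah, Normal forms and quadratic nonlinear Klein–Gordon equations, *Comm. Pure Appl. Math.* 38 (1985).

[17] Y. Shizuta, S. Kawashima, Systems of equations of hyperbolic–parabolic type with applications to the discrete Boltzmann equation, *Hokkaido Math. J.* 14 (1985).

[18] E. Tadmor, Local error estimates for discontinuous solutions of nonlinear hyperbolic equations, *SIAM J. Numer. Anal.* 28 (1991).

[19] Z. Yang, W.-A. Yong, Validity of the Chapman–Enskog expansion for a class of hyperbolic relaxation systems, *J. Differential Equations* 258 (2015).

[20] W.-A. Yong, Entropy and global existence for hyperbolic balance laws, *Arch. Ration. Mech. Anal.* 172 (2004).
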